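# Superfluid density and the exact weak-coupling phase boundary of the one-dimensional disordered Bose-Hubbard model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We locate the weakly interacting edge of the superfluid lobe of the disordered Bose-Hubbard chain at unit filling. For the quantum ground state in the thermodynamic limit, we prove that the critical disorder is $\Delta_c=(C_*+o(1))U^{3/4}$ as $U\to0$. The stiffness is positive below this line and vanishes above it. The constant $C_*$ is fixed by a quartic oscillator and by the Gross-Pitaevskii equation of state in white noise. The main step is a multiscale proof that superfluidity survives both quantum phase slips and arbitrarily weak links.

## 1. Introduction

The Bose-Hubbard model is the standard setting for transitions between superfluids and insulators [1]. In one dimension a superfluid has no condensate, and it is identified by its stiffness against a twist of the boundary conditions. With a random potential of strength $\Delta$, the superfluid fills a lobe in the $(U,\Delta)$ plane, surrounded by the Bose glass [1,2].

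The strongly interacting side of the lobe has been mapped numerically [3]. Gerster *et al.* [4] followed the other side down to $U\approx0.4$ with tree tensor networks, and matched their data to the conjectured law $\Delta_c\sim U^{3/4}$. This law rests on scaling arguments [5] and mean-field numerics [6].

The obstacle to a proof is that the potential creates arbitrarily weak links, which quantum fluctuations weaken further. Their effect has been studied by renormalization group methods and simulations [7–9], with the distribution of the links postulated or measured. Rigorous many-body results [10] concern a Gross-Pitaevskii limit, in which the coupling vanishes as the system grows. Proofs of the Kosterlitz-Thouless phase [11], including those with disorder [12], treat classical spin and height models.

In the present work we prove the $U^{3/4}$ law with its exact prefactor, taking the thermodynamic limit first.

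Section 2 introduces the model and states the result. Section 3 derives the statistics of the weak links and settles the insulating side. Section 4 reduces the superfluid side to a height model, which is renormalized in section 5. Section 6 concludes, and the appendices contain auxiliary proofs.

## 2. The disordered Bose-Hubbard model

We consider $N=L$ bosons on a ring of $L$ sites, with unit hopping:

$$H=\sum_{x,y}h_{xy}b_x^\dagger b_y+\frac U2\sum_xn_x(n_x-1),\qquad (hf)_x=(2+V_x)f_x-f_{x+1}-f_{x-1}.\tag1$$

The $V_x$ are independent and uniform in $[-\Delta,\Delta]$. Let $\Psi$ be the ground state and $E(\theta)$ the ground-state energy with total twist $\theta$. The stiffness, normalized as in [4], is $\rho_s=\frac L2E''(0)$.

Two one-dimensional problems define the constant. First, let $-2\Lambda(q,\nu)$ be the lowest eigenvalue of

$$\mathcal A=-\partial_z^2+(z^2+\nu)^2-2(1+q)z\tag2$$

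on $L^2(\mathbb R)$, and let $\nu_c$ be the unique positive root of $\Lambda(1,\nu)=0$. Second, with $\dot B$ standard white noise, define the pressure

$$\Pi(\nu)=-\lim_{R\to\infty}\frac1R\,\mathbb E\inf_\psi\int_0^R\Big[\psi'^2+(\dot B-\nu)\psi^2+\tfrac12\psi^4\Big].\tag3$$

We put $g_c=\Pi'(\nu_c)$ and $C_*=\sqrt3\,g_c^{-3/4}$. Appendix C shows that these are well defined and that $1.3<C_*<3.9$.

**Theorem.** *For every $\varepsilon>0$ there are $u_0,c>0$ such that the following holds for $0<U\le u_0$ and $0\le\Delta\le u_0$.*

*(a) If $\Delta\le(C_*-\varepsilon)U^{3/4}$, then $\mathbb P(\rho_s\ge c\sqrt U)\to1$ as $L\to\infty$.*

*(b) If $\Delta\ge(C_*+\varepsilon)U^{3/4}$, then $\rho_s\to0$ in probability as $L\to\infty$.*

**Scaling.** Set

$$\xi=\min\{U^{-1/2},(3/\Delta^2)^{1/3}\},\qquad g=U\xi^2,\qquad D=\Delta^2\xi^3/3 .$$

By compactness it suffices to treat a sequence along which $\xi\to\infty$ and $(g,D)$ converges. The limit satisfies $g>g_cD^{2/3}$ in case (a) and $g<g_cD^{2/3}$ in case (b). The symbol $o(1)$ refers to this sequence and is uniform in $L$. *Typically* means with disorder probability tending to one as $L\to\infty$.

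Lengths, durations and one-body energies are quoted in units $\xi$, $\xi^2$ and $\xi^{-2}$, ignoring rounding. Many-body sums and time integrals keep lattice units.

**One-body estimates.** The walk $\xi\sum_{x\le s\xi}V_x$ converges to $\sqrt D\,B(s)$. Let $M_I$ be one plus its Hölder-$\frac13$ seminorm on a unit interval $I$. The $M_I$ are independent and uniformly sub-Gaussian. We write $M$ for their maximum over the three intervals around a point. For an extra potential $p$, let $|p|=\xi\max_I\sum_{x\in I}|p_x|$. We use three standard facts at bounded energy.

- **(F1)** On an interval of length $l=c(M^{3/4}+|p|)^{-1}$, the Schrödinger equation for $h-p$ has a solution between $\frac12$ and $2$.
- **(F2)** The transfer matrix of a unit interval has norm at most $e^{CM}$, even with an added potential bounded by $CM^{3/2}$.
- **(F3)** Where $M$ is bounded, and for bounded durations, the heat kernel is at most $C(1+t)^{-1/2}$. Paths confined to a diffusively scaled tube give a matching lower bound away from its sides.

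The first two follow by iterating the equation in the variables $(\psi,\psi'-B\psi)$. For the third, a positive solution transforms the problem into a uniformly elliptic random walk, which obeys two-sided Gaussian bounds [13].

## 3. Density and weak links

Let $K_p=H-\mu N-\sum p_xn_x$ act on Fock space, with $\mu=\nu\xi^{-2}$. Let $\rho^p$ be the density in a ground state of $K_p$. The next two lemmas are proved in appendix A.

**Lemma 1.** *(i) One has $h-p-\mu+2U\rho^p\ge0$ as an operator, and $[h-p-\mu+U(\rho^p-1)_+]\sqrt{\rho^p}\le0$ pointwise.*

*Suppose also that $\lim g>0$, $\nu\le3$, $p\ge-\xi^{-2}$, $|p|$ is bounded, and $L^{-1}\sum V_x\le\xi^{-2}$. Then:*

*(ii) $\rho^p\le C(M^{3/2}+|p|^2)$.*

*(iii) Let $|p|=o(1)$. If an interval of half-length $\sqrt R$ has $M\le R$ and lowest Dirichlet energy at least $\nu-2/R$, then $\rho^p\le CR^{-3/8}$ at its centre.*

**Lemma 2.** *There is a $\mu$ for which $\Psi$ is a ground state of $K_0$. Typically $\nu\le3$. Moreover $\nu$ typically lies above $\nu_cD^{2/3}$ by a fixed margin in case (a), and below it by a fixed margin in case (b).*

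### 3.1 Solutions without nodes

Rescale to $D=1$ and let $\psi''=(\dot B-\nu)\psi$. The variable $z=\psi'/\psi$ obeys $dz=-(z^2+\nu)ds+dB$, and explodes at the first node. This Riccati approach to moments is that of [14].

Put $S=z^3/3+\nu z$. By Girsanov's formula, the process killed at explosion and weighted by $e^{q\int z}$ has semigroup $e^Se^{-s\mathcal A/2}e^{-S}$. The quartic oscillator is intrinsically ultracontractive [15]: for $s\ge1$ its kernel is comparable to $e^{\Lambda s}\phi(z)\phi(z')$, where $\phi$ is its ground state. Also $\phi\asymp z^qe^{-S}$ at $+\infty$ and $\phi\asymp|z|^{-2-q}e^{S}$ at $-\infty$. Therefore, for $R\ge1$,

$$\mathbb E[\psi(R)^q;\ \text{no node},\ \psi'(R)>0]\ge ce^{\Lambda R}\qquad\text{if }(\psi,\psi')(0)=(1,0),\tag4$$

$$\mathbb E[(\psi(R)^2+\psi'(R)^2)^{q/2};\ \text{no node}]\le Ce^{\Lambda R}\qquad\text{if }(\psi,\psi')(0)=(0,1).\tag5$$

At fixed $R$ these bounds carry over to the lattice for large $\xi$, by Donsker's theorem and (F2).

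### 3.2 The insulating side

In case (b) choose $\nu_1\in(0,\nu_c)$ above the typical values of $\nu$, and $q<1$ with $\Lambda(q,\nu_1)>0$. For a block of length $R$, let $\Xi$ equal $\psi(R)$ on the event in (4) and zero otherwise. Fix $R$ so that $\mathbb E\,\Xi^q>1$. Cramér's theorem gives $\alpha>0$ with

$$\mathbb P(\Xi_1\cdots\Xi_m\ge e^{\alpha m})\ge e^{-q\alpha m}$$

for large $m$.

Consider the solution at energy $\nu_1$ that equals $1$ at both ends of a bond. By Sturm comparison it stays positive and grows to at least $e^{\alpha m}$ within $m$ blocks on both sides, with probability at least $e^{-2q\alpha m}$. Choose $e^{2q\alpha m}=L^{q'}$ with $q<q'<1$. Then the ring typically contains such a bond.

By Lemma 1(i), $\sqrt{\rho^0}$ is a subsolution, and it is bounded independently of $L$. The maximum principle gives $\rho^0\le Ce^{-2\alpha m}$ at both ends of the bond. Now put the entire twist on this bond and use $\Psi$ as a trial state, as in Leggett's bound [16]. This yields

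$$\rho_s\le CL^{1-q'/q}\to0,$$

which proves (b).

### 3.3 Weak links on the superfluid side

From now on we are in case (a). Fix $\nu_1$ and $\delta>0$ such that $\nu_1-\delta>\nu_cD^{2/3}$ and typically $\nu>\nu_1+3\delta$. For large $R$, let $\nu_0$ run through a finite grid that approximates $\nu$ within $1/(4R)$. We estimate disorder probabilities for each fixed $\nu_0$, and make quantum estimates for the one that approximates $\nu$.

Cut the ring into blocks of length $R$. The *interior* of a block omits length $1$ at each end, and its *core* omits $2\sqrt R$. A block with all $M_I\le R$ is *wet* if its interior has a Dirichlet energy below $\nu_0-1/R$, and *dry* otherwise. The remaining blocks are irregular.

Put $\bar\rho=\delta/g$ in dry cores and $\bar\rho=CM^{3/2}$ elsewhere. Lemma 1 gives

$$2\rho^p\le\bar\rho\quad\text{for }|p|=o(1),\qquad h+U\bar\rho\ge\mu .\tag6$$

To a block $j$ that is not wet we assign the weight

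$$\ell_j=2\|\mathsf T_j\|\exp\Big(C{\sum}'M_I\Big).$$

For a dry block, $\mathsf T_j$ is the transfer matrix of the core at energy $\nu_1-\delta$, and the sum covers the $O(\sqrt R)$ intervals outside or at the edge of the core. For an irregular block, $\mathsf T_j=1$ and the sum covers the whole block.

For some $q>1$ and large $R$,

$$\mathbb E[\ell_j^q;\ j\text{ not wet}]\le\tfrac12 .\tag7$$

Indeed, irregular blocks contribute at most $e^{CR-cR^2}$. In a dry block, take two solutions vanishing at points $R^{-2}$ apart at the left end of the core. They have no node in the core, and they bound $\|\mathsf T_j\|$ up to a factor $CR^2$. Since $\Lambda<0$ for $q$ near $1$, (5) and Hölder's inequality bound the contribution by $e^{C\sqrt R-cR}$. If $D\to0$, blocks are wet with probability $1-o(1)$, and (7) follows from (F2).

We now fix $R$ and let constants depend on it. A *gap* is the stretch between the centres of consecutive wet blocks. Its weight $\ell$ is the product of the $\ell_j$ inside it. By (7), each gap satisfies $\mathbb E\,\ell^q\le2$ conditionally on the preceding ones.

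Restrict $h$ to the gap shortened by one unit at each end. Let $J,J'$ be short fixed intervals near these ends, and put

$$a(t)=\xi^{-1}\langle1_J,\,e^{-t\xi^2(h+U\bar\rho)+t(\nu_1+2\delta)}1_{J'}\rangle .$$

By (6), $a(t)\le1$. The integral $\int a(t)e^{-2\delta t}dt$ is a Green function at energy $\nu_1$. Its Wronskian is at most $C\ell$ by (F2), so the integral is at least $c/\ell$. Hence there is a duration $t$, determined by the disorder in the gap, with

$$a(t)\ge c/\ell,\qquad t\le\delta^{-1}\log(C\ell).\tag8$$

## 4. Superfluid stiffness

We use the stationary world-line process of $\Psi$ on a time interval $[0,\beta]$. If $W$ is the net number of jumps across a bond, then [17]

$$\rho_s=\frac L2\lim_{\beta\to\infty}\frac{\operatorname{Var}W}{\beta}.\tag9$$

Conditioning lowers the variance on average, so we are free to reveal information about the world lines.

### 4.1 A criterion for height models

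Consider integer heights $\varphi$ on a square grid wrapped around a cylinder. Let $W$ be the top height minus the bottom height. Given the revealed data, the law is proportional to a product of plaquette factors, which depend on height differences, and of weights attached to certain vertex columns called *walls*.

A plaquette is *$B$-flat* if the logarithm of its factor is within $1/B$ of an affine function, for all differences within $B$ of the actual ones.

A wall has a weight $\mathcal W$ depending on its increments $I_\tau=\varphi_{\tau+1}-\varphi_\tau$ and on hidden variables attached to its rows. The weight is a product of factors spanning at most $P$ rows. The wall comes with *gains* $G_\tau^\pm\ge0$, depending on variables within $P$ rows of $\tau$, such that

$$\int G_\tau^\pm\,\mathcal W(I)\le\int\mathcal W(I\pm e_\tau).\tag{10}$$

The integrals run over the hidden variables in those rows.

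The wall also has a strength $r\le1$, and its edge $\tau$ is *open* if $G_\tau^+G_\tau^-\ge r^2$. It may occupy an interval of up to $P$ column positions, but it counts as one column. We put $\mathcal L=P^3/r$.

Two hypotheses enter. The first concerns the heights at fixed disorder, and the second concerns the disorder.

- **(H1)** For any $j$ plaquettes and wall edges, the probability that none is $B_0$-flat or open, respectively, is at most $\epsilon_0^j$.
- **(H2)** For disjoint intervals $I_i$ of column positions, counted from any fixed starting point without going around the ring,
$$\mathbb E\prod_i\mathcal L_i^{q_1}\,1[I_i\text{ is a wall}]\le\prod_i\epsilon_02^{-|I_i|}.$$

**Proposition.** *Given $q_1>1$, there are $\epsilon_0,B_0,c>0$ with the following property. Suppose that the circumference $N_c$ is of order $L$ and that (H2) holds. Then typically the walls are such that (H1) implies $\operatorname{Var}W\ge cN_r/N_c$ along a sequence of row numbers $N_r\to\infty$.*

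Here and below, estimates are required only at a distance from the top and bottom that exceeds a constant depending on $L$.

### 4.2 Hubs and lanes

Fix $q_1\in(1,q)$. We choose further constants in this order: $B_1$ large, $w$ small, and then $T$, $\ell_0$ and $d$ large. Finally $\xi\to\infty$. A gap is *ordinary* if $\ell\le\ell_0$, and a *barrier* otherwise. Ordinary gaps have bounded length and bounded $M$.

At the centre of the $i$th wet block we place *hubs* $(i,\tau)$ at times $(\tau+s_i/3)T$. Here $s_i\in\{0,1,2\}$ differs between neighbours. A hub is a box of width $8w$ and duration $w^2$. In the middle of its bottom and top sides are three adjacent ports of width $2w$.

Let $k(x,y)$ be the one-body weight of paths that cross the box between port sites $x$ and $y$. We mark such a crossing as a *passage* with probability $\vartheta/(\xi k(x,y))$. For a small constant $\vartheta$ this is at most one, by (F3). The one-body weight of a passage is then $\vartheta/\xi$, whatever its endpoints.

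Hubs are joined by three kinds of directed edges, each with a *lane*.

- A vertical edge joins $(i,\tau)$ to $(i,\tau+1)$. Its lane is the strip between their middle ports.
- Across an ordinary gap, an edge joins the two hubs of row $\tau$, from the earlier to the later.
- Across a barrier, edges in both directions join row $\tau$ to row $\tau+P$. Here $P=\lceil t/T\rceil+2$, with $t$ from (8).

The last two kinds use the side ports and the region between the vertical lanes, outside the boxes. Lanes are disjoint, except those of the same barrier.

Cut all world lines at their passages. Let $n_v$ count the passages of hub $v$, and let $n_e$ count the pieces that run along edge $e$ inside its lane. Let $\lambda_e$ be the total weight of one additional such piece, in the potential of those present.

The bosonic path measure factorizes over the pieces, with a factor $1/n_e!$ for each edge, apart from the interactions. At each hub it contains a sum over pairings of incoming and outgoing pieces. Summing over pairings and passage shapes gives the hub weight

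$$Z_v=(\vartheta/\xi)^{n_v}\,n_v!\,\kappa_v,\tag{11}$$

where $\kappa_v$ is the mean interaction weight of the passages.

Call a family of events *rare* if any $j$ of them occur together with probability at most $o(1)^j$, uniformly in the disorder. Bounded unions of rare families are rare.

**Lemma 3.** *The failures of the following statements, indexed by hubs and edges, are rare.*

*(a) Adding, removing or moving endpoints at a hub changes $\log\kappa_v$ by $O(w^2)$ per endpoint, for any bounded number of them.*

*(b) On vertical and ordinary edges $\lambda_e\asymp\xi$. Adding or removing boundedly many pieces multiplies $\lambda_e$ by $1+o(1)$.*

*(c) On barrier edges $\lambda_e\ge c_T\,\xi e^{-P}/\ell$.*

*(d) $c\xi\le n_v\le C\xi$.*

*(e) On vertical and ordinary edges $n_e\ge c\lambda_e$.*

*The constants in (a), (d) and (e) do not depend on $T$. Only those for ordinary edges in (b) depend on $\ell_0$.*

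*Proof.* Since $\Psi$ minimizes $K_0$ in Fock space, the variational principle and $b+b^\dagger\le n+1$ give, for time-dependent $p$ and $s\ge0$,

$$\Big\langle\mathcal T\exp\!\int\!\sum_x[p_xn_x+s_x(b_x+b_x^\dagger)]\Big\rangle\le\exp\!\int\!\sum_x[(p_x+s_x)\rho_x^{p+s}+s_x].\tag{12}$$

Every term of the expansion in $s$ is nonnegative.

*Statements (a)–(c).* Suppose that a one-body path law has density at most $f(x,t)$. By Jensen's inequality its mean interaction weight is at least $e^{-\mathcal X}$, where $\mathcal X=U\int\sum fn$ is its *exposure*. By (F3) we may take $f=C/\xi$ in a vertical or ordinary lane. For bridges we may take $f=C(1+t')^{-1/2}$, with $t'$ the time to the nearer end.

Apply (12) with $p=\alpha U\sum f$, summed over any chosen set of these laws, and use Lemma 1(ii). The term $|p|^2$ contributes $o(1)$ per law. Since $\alpha$ can be any constant, exposures above a fixed bound are rare. In a hub this bound is $Cw^2$, which also gives $n_v\le C\xi$.

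Inserting one passage therefore costs a factor between $e^{-Cw^2}$ and $1$. Changing an endpoint or adding a pair of endpoints alters at most two passages of each pairing, so (a) follows.

In a lane, the interacting one-path law still has density $O(1/\xi)$. Its mean interaction with any single piece is thus $O(1/\xi)$, which proves (b).

For (c), take the lane law in the potential $U\bar\rho$, with density $f$. Its total weight is at least $c_T\xi/\ell$, by (8) and (F3). Use $p=\alpha U\sum f/P$. Only $O(P)$ lanes overlap, so $|p|=o(1)$ and (6) applies. Thus $U\int\sum f(n-\bar\rho)>P$ is rare, and Jensen's inequality gives (c).

*Statement (d).* Take a time interval $J$ of small duration $s_0>3w^2$, centred on the hub. Put $p=-\xi^{-2}/(4R)$ on the interior of the block during $J$. Test Lemma 1(i) on the Dirichlet ground state of the interior. This shows that $\rho^p$ has mass at least $c\xi$ there. By (12), except rarely, at least $8c_1\xi$ particles visit the interior during $J$, with $c_1$ independent of $s_0$.

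Call a particle *resident* if it stays in the block during $J$, and starts and ends at distance at least $\frac12$ from the block's ends. A visitor that is not resident crosses one of two fixed intervals of length $\frac12$, in one of two directions.

The one-body weight of such a crossing, per unit of its initial and final times, is the corner element of a Dirichlet heat kernel. Its Laplace transform is $1/\det(h-\mu+\lambda)$. After a bounded energy shift, the weight is therefore $O(1/\xi)$ times the density of a sum of independent exponentials with rates $\asymp j^2\xi^{-2}$. So it is at most $Cs_0\xi^{-3}$.

Deleting a crossing from $x$ to $y$ lowers the interaction and leaves insertions $b_x$ and $b_y^\dagger$. By (12) with $s_x=s_y=1/\xi$, the probability of at least $k=c_1\xi$ crossings is at most

$$\frac{(Cs_0\xi^{-3})^k}{k!}\Big\langle\mathcal T\Big(\int_Jb_x\Big)^k\Big(\int_Jb_y^\dagger\Big)^k\Big\rangle\le(Cs_0c_1)^ke^{Cs_0\xi}\le e^{-c\xi}$$

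for small $s_0$. The same computation applies to many hubs at once. So, except rarely, there are $4c_1\xi$ residents.

Now condition on everything but the residents' paths and marks during $J$. The particle number in the block at each time is then fixed, and so is the bridge exposure. When this exposure is bounded, each resident makes a passage with probability at least $c$, given all the others. A binomial estimate gives (d). Different hubs are conditionally independent.

*Statement (e).* Fix $k$ and suppose that (a), (b) and (d) hold near $e$. Add $k$ pieces on $e$. Feed the first hub from $k$ sources at its central site, during a unit interval shortly before it. Drain the second hub into $k$ sinks in the same way.

By Jensen's inequality, each feeding or draining path has time-integrated weight at least $c\xi^2$, outside a rare exposure event. By (11), each hub contributes at least $c^k$. Hence

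$$\xi^{4k}\,\mathbb E\Big[\Big(\frac{c\lambda_e}{n_e+k}\Big)^k;\text{ these bounds hold}\Big]\le\Big\langle\mathcal T\Big(\int b^\dagger\Big)^k\Big(\int b\Big)^k\Big\rangle\le(C\xi^2)^{2k}.$$

The last step is (12) with $s=k\xi^{-2}$. The constants depend on neither $k$ nor $T$, and the bound multiplies over well separated edges. Markov's inequality, with $k$ arbitrarily large, gives (e). ∎

### 4.3 Walls and heights

A particle needs $P$ rows to cross a barrier. To return to its starting row, the current must run backwards along vertical edges. We spread this descent over several columns.

Put $P_i=0$ for ordinary gaps, and let $u_i$ be the minimal solution of

$$u_i=(u_{i-1}+P_i-d)_+ .$$

Gap $i$ is *active* if it is a barrier or if $u_{i-1}>0$. The active gaps and their neighbours form maximal intervals, which will be our walls. A wall with $j$ barriers has at most $\sum P_i/d$ active ordinary gaps. It therefore has $m\le3j+\sum P_i/d$ gaps in all.

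Consider each edge outside the walls or in one of their two outer gaps. Choose $m_e$ uniformly in $\{0,\dots,\min(B_1,n_e)\}$, and tag that many of its pieces at random. Reveal all pieces except the passages, the tagged pieces, and the lane pieces inside walls.

For each such edge we also reveal a list containing one collection of $m$ pieces for every $m\le B_1$. Entry $m_e$ is the actual collection. The other entries are independent samples from the normalized lane weights.

The remaining law is the product of the $Z_v$, the weights of the pieces inside walls, and factors $z_e(m_e)$. If $k$ pieces of $e$ are untagged and Lemma 3 holds there, then

$$z_e(m)\propto(1+o(1))\,\lambda_e^m\,\frac{k!}{(k+m)!}.$$

Currents are conserved at the hubs. Up to revealed constants, the $m_e$ are therefore differences of heights on the faces, and $W$ is the top height minus the bottom height. Hubs become plaquettes and gaps become vertex columns. In each wall we reveal the height differences between its two outer gaps, so that it becomes a single column.

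Suppose that Lemma 3 holds around a plaquette and that its four $m_e$ lie in $[B_0,B_1-B_0]$. The logarithm of its factor is then affine up to $O(B_1w^2)+o(1)$, so the plaquette is $B_0$-flat.

**Gains.** Take an integer 1-Lipschitz function $\pi$ on the gaps of a wall, equal to $\tau$ at both ends. Its *plus route* crosses gap $i$ to the right, starting in row $\pi(i)+u_{i-1}$. Its *minus route* crosses gap $i$ to the left, ending in row $\pi(i)-u_{i-1}$. Between gaps both routes follow vertical edges, descending at most $d+1$ rows or ascending one.

We send a unit current along a route by adding a piece on each forward edge and removing one on each backward edge. Adding has gain $\lambda_e/(n_e+1)$. Removing has gain $\sum1/\lambda_e$, where the sum runs over the pieces of $e$ and $\lambda_e$ is evaluated without the piece concerned. Both gains convert the lane measure exactly into the one with the new count. At each hub we multiply by a lower bound on the ratio of the weights (11), uniform in the endpoints. In the outer gaps we use $z_e(m\pm1)/z_e(m)$. The sum over $\pi$ of the resulting products, divided by $3^m$, satisfies (10).

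Where Lemma 3 holds, the factors obey the following lower bounds.

| Element of a route | Lower bound |
|---|---|
| Hub, or backward edge | $c$ |
| Forward vertical edge | $c_T$ |
| Forward edge in an active ordinary gap | $c_{T,\ell_0}$ |
| Barrier | $c_Te^{-P}/\ell$ |
| Inactive gap, both routes together | $1/4$ |

The last line holds because the two routes use the same edge in opposite directions. In an outer gap it requires $0<m_e<B_1$.

The descents total at most $\sum P_i+m$ rows. Taking $d$ large absorbs $c_{T,\ell_0}$. We may thus choose a range $O(m+\sum P_i)$ and a strength for which

$$\mathcal L\le\prod_{\text{barriers}}C_T\,C^{P_i}\ell_i\le\prod_{\text{barriers}}C_T\,\ell_i^{1+C/T}.\tag{13}$$

The second inequality uses (8) and the fact that $c$ does not depend on $T$. This step is what makes the threshold sharp.

**Verification of the hypotheses.** Call $(i,\sigma)$ bad if Lemma 3 fails at a hub or edge that a route with $\pi(i)=\sigma$ could use, in gap $i$ or in the column to its right. Bad cells are rare. Lemma 4 of appendix B bounds the probability that prescribed rows have no good $\pi$. The choices of the $m_e$ fail independently, with probability $O(B_0/B_1)$. Hence (H1) holds.

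For (H2), use $m\le\sum(3+P_i)$ and sum (13) over the nonempty sets of barrier positions. This bounds the contribution of an interval of $m$ gaps by $2^{-m}\epsilon$, provided that

$$\epsilon=\mathbb E\big[4^{3+P}(C_T\ell^{1+C/T})^{q_1};\ \ell>\ell_0\big]\le1 .$$

For large $T$ the power of $\ell$ here is below $q$, so $\epsilon\to0$ as $\ell_0\to\infty$. The bounds multiply over disjoint intervals. Applied to initial parts of walls, they also show that typically all walls have length $O(\log L)$.

There are $\beta/(T\xi^2)$ rows and at most $L/\xi$ columns. The Proposition and (9) give $\rho_s\ge c/\xi\ge c\sqrt U$, which is part (a).

## 5. Renormalization of the height model

It remains to prove the Proposition. Besides summing over variables, we use two exact operations.

- To *tie* heights to a linear function of other heights is to reveal the differences between them.
- To *split* a factor $F=\sum F_j$, with $F_j\ge0$, is to draw $j$ with probability $F_j/F$ and reveal it. This replaces $F$ by $F_j$.

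### 5.1 The class of models

Let $n$ be a large integer. At level $k$ lengths are measured in units $n^k$. Plaquettes have unit height and width between $1$ and $4$. Each height is either real or integer, and integer heights are called *pinned*. A real height can be pinned by revealing its fractional part.

A plaquette is *smooth* if its factor is $F=e^{u_0}\prod_i(u_i)_+$, with the $u_i$ affine in the height differences. Otherwise it is a *defect*, and its factor need only be invariant under common integer shifts. The pinned vertices are the corners of defects and the vertices of walls. The first and last rows always consist of defects, so $W$ is retained throughout.

Let $Y$ indicate a defect. The *cost* of a smooth plaquette is

$$X=\frac1{\text{width}}\ \sup_{|f|\le1}\sum_i\Big(\frac{u_i(\varphi+f)}{u_i(\varphi)}-1\Big)^2,$$

where $|f|$ is the largest slope along a side. Defects have $X=0$. Then

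$$F(\varphi+f)F(\varphi-f)\ge(1-CX|f|^2)F(\varphi)^2 .\tag{14}$$

Also, $\log F$ is affine up to $CX|f|^2$ when this quantity is small. Pairing opposite shifts to cancel linear terms is Pfister's device [18].

Walls as in section 4.1 are called *raw*. A wall is *reduced* if its weight is $\prod_\tau w_\tau(I_\tau)$, with each $w_\tau$ log-concave on at most $B_2$ integers. Its edge is open if $v(w_\tau,I_\tau)\ge r$, where

$$v(w,I)=\frac{1-m}{m^2},\qquad m=\sup_t\frac{w(I)e^{tI}}{\sum_kw(k)e^{tk}} .$$

The properties of $v$ are collected in Lemma 5 of appendix B. A reduced wall can be regarded as raw, with strength $c\min(r,1)$.

Let $A$ indicate a closed wall edge. Call sites *separated* if they are more than $10$ grid steps apart. Our induction hypothesis is that, for every separated family,

$$\mathbb E\Big[\prod Y\prod X\prod A\Big]\le\prod\bar y\prod\bar x\prod\bar a,\tag{15}$$

with deterministic bounds that may depend on the column.

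### 5.2 Smoothing

This operation acts on a chosen set of plaquettes and has parameters $1\ll b\ll B$.

1. In each plaquette, reveal the four differences plus independent noise uniform in $[-B/2,B/2]$. This restricts the factor to a box. If $\log F$ is affine up to $1/B$ on the box, split off an exponential minorant $F_0\ge e^{-2/B}F$. Every other outcome is declared a defect, and old defects remain defects.
2. At a pinned vertex whose four plaquettes received $F_0$, the weight is $e^{s\varphi}$ times indicators, with $s$ revealed. Add to $\varphi$ a variable in $[0,1)$ with density proportional to $e^{su}$. The height becomes real. The exponentials are now evaluated at the new height, and the indicators at its integer part.
3. Reveal the differences again, with noise of density proportional to $(b^2-t^2)_+^2$. If the new window, enlarged by one, lies inside the box, the indicator is redundant and the plaquette is smooth. Otherwise declare a defect.

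A $B$-flat plaquette fails only through independent noise, with probability $O(b/B)$. Its new cost is at most $C\sum(b-|t|)^{-2}$, summed over the last four noise variables. This has mean $C/b^2$.

We apply smoothing once to the initial model, leaving the walls pinned. By (H1) this gives (15) with bounds as small as we wish.

We also use it to *heal* a reduced wall whose strength has reached a large constant $r_*$. The wall factors are included in the adjacent plaquettes, and the two adjacent columns are smoothed. By Lemma 5(c), open edges and small costs ensure flatness.

### 5.3 Coarse graining

Assume that walls are at least $50n$ apart. Keep every $n$th row, and a set of columns with spacings in $[n,3n]$ that includes the walls. Tie the fine heights to the bilinear interpolation of the coarse ones, with the exceptions listed below.

Away from the exceptions, slopes are divided by $n$. The coarse factor is then smooth, and its cost is at most the area average $\langle X\rangle$ of the fine costs.

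**Isolated defects.** Consider a group of defects of diameter at most $10$, at distance more than $100$ from all others. Surround it by a square whose boundary is separated from it, and by one more ring of vertices. Tie the square to a single integer $j$. Tie the ring to the height $\varphi$ assigned to the nearest coarse vertex.

The plaquettes between the square and the ring give a log-concave weight $w(j-\varphi)$. Summing over $j$ leaves a periodic factor $F(\varphi)$. If the coarse vertex is pinned anyway, this factor is constant. Otherwise split off the constant $\inf F$. On success the defects have disappeared. On failure, declare the four coarse plaquettes at that vertex to be defects.

Let $t_*$ maximize $w$ on $\mathbb Z-\varphi$. Unimodality gives $\inf F\ge F(\varphi)-w(t_*)$. If all ring costs at $t_*$ are at most $\eta$, then (14) and maximality give $w(t_*\pm j)\ge w(t_*)/2$ for $j\le c\eta^{-1/2}$. If they are not, $w(t_*)/F(\varphi)$ is itself at most the conditional probability of a larger cost. In both cases

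$$\mathbb P(\text{failure}\mid\varphi)\le C\sqrt\eta+\mathbb P(\text{some ring cost}>\eta\mid\varphi).\tag{16}$$

These ties add at most $C\sum YX$ to a coarse cost, where the sum runs over nearby separated pairs.

**Other defects.** Each of these has two separated defects within distance $110$. Tie its corners to their nearest coarse vertices. Declare every coarse plaquette containing one of these corners to be a defect.

**Walls.** Tie the two fine columns next to a wall to the linear interpolation of the wall's coarse heights. If a coarse wall edge has a defect within distance $n$, reveal all its fine increments and call it closed.

For any other coarse wall edge, the $2n$ adjacent fine plaquettes give a factor $\mathcal F(I_1,\dots,I_n)$, which we absorb into the wall. The adjacent coarse cost is at most $C\langle X\rangle$, with the absorbed plaquettes omitted. This factor $C$ does not accumulate, because the plaquettes that carry it are absorbed or replaced at the next operation.

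There are three cases. In each we describe the outcome when the absorbed costs are sufficiently small.

*Raw wall with $P>n/10$.* The intermediate heights become hidden variables. Define

$$G'^{\pm}=\frac1n\sum_\tau G_\tau^\pm\,\frac{\mathcal F(I\pm e_\tau)}{\mathcal F(I)},$$

summing over the middle half of the fine edges. This satisfies (10). If half of these edges are open, then (14) and Cauchy-Schwarz give strength $r/8$. The range becomes at most $P/n+2$.

*Raw wall with $P\le n/10$.* Define the same gains, reveal the variables within $P$ rows of the coarse rows, and sum over the others. The weight factorizes into functions $w(I)$. By (10),

$$\gamma(I):=\frac{\sqrt{w(I+1)w(I-1)}}{w(I)}\ge\mathbb E\big[\sqrt{G'^+G'^-}\,\big|\,I\big].$$

This is at least $r/16$ if half of the middle edges are open with conditional probability at least $\frac12$.

For a small constant $\theta$, split $w$ into point masses and the log-concave triples

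$$\big(\theta_kw(k-1),\ (1-2\theta)w(k),\ \theta_kw(k+1)\big),\qquad\theta_k=\theta\min(1,1/\gamma(k)).$$

With probability $1-2\theta$ the triple centred at the actual value is drawn. The wall is now reduced, with strength $\theta r/16$.

*Reduced wall.* The supports are bounded, so $\log\mathcal F$ is nearly affine on all of them. Split off an exponential minorant, and reveal the increments if this fails. Summation gives a convolution of tilted $w_\tau$. Restrict it to a uniformly placed window of length $B_2$ containing the actual value.

Suppose that half of the fine edges are open with conditional probability at least $\frac12$. By Lemma 5(b,d), the new edge is open at strength $\min(cnr,r_*)$, unless the actual value is within $4r_*$ of the ends of the window. Here $c$ is an absolute constant. This growth is the counterpart of the Kane-Fisher healing of a weak link [19].

**The recursion.** Every new variable is bounded by sums of products of three kinds of terms: nearby separated old variables, independent failures, and conditional probabilities as in (16). For the conditions on wall edges we use $1[x>\frac12]\le2x$.

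Variables summed in different places are independent given the new model. In (15), the conditional probabilities can therefore be replaced by the corresponding indicators. Separated coarse sites have separated neighbourhoods. Hence (15) is reproduced, with

$$\bar y'\le C_n\bar y\,(\bar y+\sqrt\eta+\bar x/\eta),\qquad\bar x'\le\langle\bar x\rangle+C_n\bar y\bar x,\qquad\bar a'\le2^{n+1}\bar a^{\,n/50}+a_0/2 .\tag{17}$$

Unaveraged bounds on the right denote local maxima. Next to a wall, $\langle\bar x\rangle$ carries the factor $C$ noted above. The constant $a_0$ can be made arbitrarily small by taking $\theta$ small, $B_2$ large, and $\bar x,\bar y$ small near the walls.

### 5.4 Merging walls

Before each coarse graining, take every maximal chain of two or more walls with spacings below $100n$. Add margins of $20$ columns on both sides, and let $m$ be the total number of columns. Pin the two outer columns and tie them together. Regard the interior heights, measured relative to them, as hidden variables. This gives a single raw wall.

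To change the increment in row $\tau$, choose a 1-Lipschitz $\pi$ that equals $\tau$ throughout the margins. Shift column $i$ by $\pm1$ above row $\pi(i)$. Multiply the gains of the walls crossed and the ratios of the plaquette factors. The sum over $\pi$, divided by $3^m$, satisfies (10), by (10) for the old walls and a change of the hidden heights.

Suppose that some $\pi$ meets only open edges and smooth plaquettes with $X\le\eta$. By (14) the new edge is then open, with

$$r'=c^m\prod_i\min(r_i,1),\qquad P'\le\max_iP_i+Cm .\tag{18}$$

Among any set of closed rows, either half have an obstruction in the margins or half have no good crossing of the central part. The margins separate the central part from all outside variables. We may thus apply Lemma 4 to the measure weighted by those variables. It follows that (15) persists, with $\bar a\le Ca_0^{\,c}$ for absolute constants. For large $n$ and small $a_0$, the next application of (17) restores $\bar a\le a_0$.

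### 5.5 Iteration

We heal a wall at level $k$ only if it is at distance at least $\Gamma_k/2$ from all other walls, where $\Gamma_k=2^k\Gamma_0$. Choose the constants in the order

$$n,\quad\eta,\quad b,\quad B,\quad r_*,\quad a_0,\quad(\theta,B_2),\quad\Gamma_0,\quad(\epsilon_0,B_0),$$

with $x_*=C/b^2\ll\eta^2$ and $b/B,\,a_0\ll\eta$.

**Control of the costs.** As long as $\bar y\le\eta$ and $\bar x\le\eta^2$, (17) gives $\bar y'\le n^{-3}\bar y$. A healing at level $k$ creates bounds $\eta$ and $x_*$ on two columns. After $t$ more steps its contribution to $\bar y$ is at most $\eta n^{-3t}$, on boundedly many columns. It therefore adds at most $Cx_*n^k$ in total to the integral of $\bar x$ around the ring.

The spacing of the healings then bounds their combined contribution at level $K$ by

$$Cx_*\sum_{k\le K}\big(n^{k-K}+\Gamma_k^{-1}\big)\le Cx_* .$$

Within $n^2$ steps of a surviving wall, a healing at level $k$ matters only if $n^{K-k+3}\ge\Gamma_k$. There $\bar x$ and $\bar y$ are at most $C_n/\Gamma_0$, plus the small initial contribution. All the smallness conditions are thus maintained.

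**Disappearance of the walls.** Our bookkeeping resembles that for percolation on stretched lattices [20], and (18) parallels the estimate for composite links in [8]. Give a wall the count

$$\phi=\Big\lceil\frac{\log(r_*/r)}{\log(cn)}\Big\rceil+\lceil3\log_nP+C\rceil,$$

omitting the second term if the wall is reduced. By section 5.3, each step lowers a positive count by at least one. Fix $q_2\in(1,q_1)$. For large $n$, the initial walls obey $n^{q_2\phi}\le C\mathcal L^{q_1}$.

We group the walls into clusters with counters $\Phi$, starting from single walls with $\Phi=\phi$. At level $k$ we proceed as follows.

1. Join each maximal chain of $j$ clusters with spacings at most $\Gamma_k$, and set
$$\Phi=\sum_i\Phi_i+(j-1)\lceil C+\log_n\Gamma_k\rceil .$$
2. Heal the clusters with $\Phi=0$.
3. Merge nearby walls, coarse grain, and lower every counter by one.

Inside a cluster, add up the counts of its walls, together with $C+\log_n^+(\text{spacing})$ for each pair of consecutive walls. By (18), merging does not increase this sum. Each step lowers it by at least one unless it is zero, so it never exceeds $\Phi$. A cluster with $\Phi=0$ is therefore one isolated reduced wall of strength $r_*$, and can be healed.

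By induction, a cluster has diameter at most $n^{k+\Phi}$ in the original units. The interval of a healed wall can thus be added to an adjacent plaquette.

Put $y=n^{q_2}$. Let $z_k$ bound the sum, over all possible histories of a level-$k$ cluster with a given left end, of the mean of $y^\Phi$ on the event that its walls are present. By (H2), $z_0\le C\epsilon_0$ and

$$z_{k+1}\le y^{-1}\sum_{j\ge1}z_k^{\,j}\big(C\Gamma_k^{1+q_2}n^k\big)^{j-1}.$$

If $2^{2+q_2}n\le y$ and $\epsilon_0$ is small, induction gives $z_k\le z_0(2/y)^k$.

Choose $K$ with $(2n)^K\ll L\ll(y/2)^K$. The probability that some chain reaches $k+\Phi\ge K$ at a level $k\le K$ is at most $CL(2/y)^K\to0$. The first such chain is shorter than the ring, so (H2) does apply. Typically, then, no wall survives to level $K$.

**The last scale.** Continue until fewer than $n^2$ columns remain. Pin all heights and reveal all horizontal differences. The row increments are then conditionally independent.

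With probability at least $\frac12$, a row has no defects and small total cost, so that $\gamma\ge\frac12$ by (14). A value with $\gamma\ge\frac12$ has conditional probability at most $\frac12$. An integer variable therefore has variance at least $\frac14\mathbb P(\gamma\ge\frac12)$. Each of the remaining rows, of which there are at least $cN_r/N_c$, thus contributes a constant to $\operatorname{Var}W$. This proves the Proposition and the Theorem. ∎

## 6. Conclusions

We have shown that the superfluid lobe leaves the origin along $\Delta_c\simeq C_*U^{3/4}$. The same linear problem governs both sides of the line. Above it, the weakest link of a ring is much weaker than $1/L$ and destroys the stiffness. Below it, the inverse link strengths have a finite moment of order greater than one. Quantum fluctuations change the exponent by an arbitrarily small amount, so they cannot use up this margin.

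The threshold $u_0$ is not explicit, and the lower bound $c\sqrt U$ is not expected to be optimal. We have not addressed the decay of the correlation functions or the universality class on the line.

## Appendix A. Local occupation numbers and chemical potential

**Proof of Lemma 1.** Absorb $p$ into $h$, and let $\Omega$ be the ground state, with energy $E$. The operator inequality in (i) is $\langle[b(f),[K_p,b^\dagger(f)]]\rangle\ge0$.

For $\mathbf x=(x_1,\dots,x_k)$ put $\Omega_{\mathbf x}=b_{x_1}\cdots b_{x_k}\Omega$ and $\phi_k=\|\Omega_{\mathbf x}\|$. Commuting the annihilators through $K_p$ gives

$$\Big[K_p-E+\sum_i(h_i-\mu+Un_{x_i})+U\sum_{i<j}\delta_{x_ix_j}\Big]\Omega_{\mathbf x}=0 .\tag{A1}$$

Take the scalar product with $\Omega_{\mathbf x}$. Using $K_p\ge E$ and Cauchy-Schwarz on the hopping terms, as in [21], we obtain

$$\phi_k\sum_i(h_i-\mu)\phi_k+U\sum_i\phi_{k+1}(\mathbf x,x_i)^2\le0 .\tag{A2}$$

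Cauchy-Schwarz also gives $\phi_{k+1}(\mathbf x,x_i)^2\ge\phi_k^4/\phi_{k-1}(\mathbf x\setminus x_i)^2-\phi_k^2$. The case $k=1$ completes (i).

Let $f>0$ solve $(h-5\xi^{-2}+Uf^2)f=0$. We claim that

$$\phi_k\le\prod_if(x_i).\tag{A3}$$

Suppose that this holds for $k-1$, but that the ratio of the two sides has maximum $a>1$. At the maximizer, (A2) gives $U(a^2-1)\sum_if(x_i)^2\le0$, a contradiction.

We next need a local estimate. Let $f\ge0$ obey $(h'+Uf^2-\epsilon\xi^{-2})f\le0$ on an interval of half-length $r\ge l$. Here $h'$ is a bounded energy shift of $h$, nonnegative on the interval. Multiply by $\chi^4f$, with $\chi$ a tent function, and sum by parts. Cauchy-Schwarz gives

$$\xi^{-1}\sum\chi^4f^4\le C(r^{-3}+\epsilon^2r).$$

The two end bonds are negligible, since the maximum principle gives $f^2\le C\xi$ in our applications. Divided by the solution in (F1), $f$ is nondecreasing on one side of any point. So at the centre

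$$f^4\le Cl^{-1}(r^{-3}+\epsilon^2r).\tag{A4}$$

Taking $r=l$ and using (A3) proves (ii).

Where $M$ is bounded, (A1) with $k=1$ and a cutoff gives $\sum\|(b_{x+1}-b_x)\Omega\|^2\le C/\xi$ on each unit interval. Let $\bar b$ be the average of $b_y$ over $\sqrt\xi$ sites next to $x$. Then $\|(b_x-\bar b)\Omega\|=o(1)$. By Cauchy-Schwarz and (A3) with $k\le3$, also $\|(b_x^2-\bar b^2)\Omega\|=o(1)$. Since $[\bar b,\bar b^\dagger]=o(1)$, we obtain

$$\langle n_x(n_x-1)\rangle\ge\rho_x(\rho_x-o(1)).\tag{A5}$$

Now (A2) allows us to apply (A4) to $f=\sqrt\rho$, with $r=\sqrt R$, $\epsilon=4/R$ and $l=cR^{-3/4}$. This proves (iii). ∎

**Proof of Lemma 2.** Represent Fock vectors by polynomials in $(z_x)$. A polynomial is *stable* if it has no zero with all $\operatorname{Im}z_x>0$.

The one-body evolution is a substitution with positive coefficients, so it preserves stability. The interaction multiplies $z_x^k$ by $e^{-tUk(k-1)/2}$. This is a nonnegative multiplier sequence in the sense of Laguerre, and such sequences preserve stability [22].

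Apply the Trotter formula to $(1+\sum z_x)^m$ and set all variables equal. The result has real zeros and coefficients $\binom mN\langle1,e^{-\beta H_N}1\rangle$. Newton's inequalities and $\beta\to\infty$ show that the ground-state energy is convex in $N$. Hence $\mu$ exists.

Testing Lemma 1(i) on constants gives $\mu\le2U+L^{-1}\sum V_x$. This proves $\nu\le3$ and settles the case $g\to0$.

Otherwise fix a deterministic $\nu\le3$, and let

$$\mathcal G(\psi)=\langle\psi,(h-\mu)\psi\rangle+\tfrac U2\sum\psi^4 .$$

Coherent states give $\inf K_0\le\min\mathcal G$. Conversely, $\inf K_0\ge\mathcal G(\sqrt\rho)-o(UL)$ typically. To see this, use (A5) where $M\le M_0$. Elsewhere use $\langle n(n-1)\rangle\ge\rho^2-CM^{3/2}$, and then let $M_0\to\infty$.

Dirichlet-Neumann bracketing, the law of large numbers and Donsker's theorem show that

$$-g\xi^2L^{-1}\min\mathcal G\to D^{4/3}\Pi(\nu D^{-2/3}),$$

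read as $\nu_+^2/2$ for $D=0$. By convexity, the value of $\nu$ at unit filling approaches the set where $D^{2/3}\Pi'(\nu D^{-2/3})=g$. Since $\Pi'$ is continuous and nondecreasing, the lemma follows. ∎

## Appendix B. Crossings and log-concave sequences

**Lemma 4.** *On $\{0,\dots,m\}\times\mathbb Z$, suppose that any $j$ cells are all bad with mass at most $\epsilon^j$, where $\epsilon$ is small. Say that row $\tau$ fails if no 1-Lipschitz $\pi$ with $\pi(0)=\pi(m)=\tau$ avoids the bad cells. Then any $j$ rows all fail with mass at most $(2\epsilon^{1/28})^j$.*

*Proof.* We use the construction of [23]. Start anywhere in row $\tau$. Allow steps upward from bad cells, and steps downward or diagonally downward from any cell. The highest reachable cells are good and form a 1-Lipschitz graph.

If row $\tau$ fails, a self-avoiding path of some length $l_\tau$ therefore reaches $(0,\tau+1)$ or $(m,\tau+1)$. At least half of its steps start in bad cells, and there are at most $2\cdot4^{l_\tau}$ such paths.

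By Vitali's covering lemma, some subfamily of the $j$ paths is disjoint and has total length at least $j/7$. The union bound is at most

$$\epsilon^{j/28}\Big(1+2\sum_{l\ge1}4^l\epsilon^{l/4}\Big)^j .\qquad∎$$

**Lemma 5.** *For finitely supported log-concave weights the following hold.*

*(a) $v\ge2\gamma$ and $\gamma\ge c\min(v,1)$.*

*(b) Restriction to a window containing $[I-B,I+B]$ leaves $v$ at least $\frac14\min(v,B)$.*

*(c) Given $B$ and $\epsilon$, if $v$ is large enough then $\log w$ is affine up to $\epsilon$ on that window.*

*(d) Let $w=w_1*\dots*w_n$, and condition the summands $I_i$ on their sum $I$. Suppose that, with probability at least $\frac12$, half of them have $v(w_i,I_i)\ge r$. Then $v(w,I)\ge cnr$.*

*Proof.* Normalize $w(I)=1$. Then $v=s+s^2$, where $s$ is the infimum over tilts of $\sum_{k\ne I}w(k)$.

(a) The two neighbours give $s\ge2\gamma$. The tilt that balances them gives $s\le2\gamma/(1-\gamma)$.

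(b) If one of $w(I\pm B)$ is at least $\frac12$, the window contributes at least $B/2$. Otherwise log-concavity shows that it contains half of the sum.

(c) Suppose that the slope of $\log w$ drops by $4\kappa$ across the window, with $\kappa\le1/B$. Tilt the slope at $I$ to $\pm\kappa$, choosing the sign so that $w$ decays at rate $\kappa$ on both sides of the window. Then $s\le C/\kappa$.

(d) A log-concave law with maximum $m$ has variance comparable to $(1-m)/m^2$ [24]. Tilt so that the sum has mean $I$. Its variance $\sum\sigma_i^2$ is then at most $Cv(w,I)$.

The probability of $I$ is comparable to the maximum. Indeed, suppose that the mode is $I+j$, with ratio $e^{\kappa j}$. Balancing the first moments on the two sides gives $j^2/2\le\kappa^{-2}$.

It follows that conditioning on the sum increases the probabilities of $I_i$ by at most a constant factor. The only possible exception is one index carrying more than half of the variance. Hence at least $n/8-1$ indices have $\mathbb P(v(w_i,I_i)\ge r)\ge c$ without conditioning.

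A point with $v\ge r$ has probability at most $m_r$, where $(1-m_r)/m_r^2=r$. If $\sigma_i^2\le cr$, the mode is not such a point. By log-concavity their total mass is then at most

$$\min(1-m_i,\,2m_r/m_i)\le C(\sigma_i^2/r)^{1/3}.$$

Thus $\sigma_i^2\ge cr$ for all these indices. ∎

## Appendix C. The constant and comparison with the literature

For $\nu\ge0$, the lowest eigenvalue of (2) increases strictly with $\nu$. Take $q=1$. A Gaussian trial density with mean $2/3$ and variance $0.23$ has negative energy at $\nu=0.35$. The inequality $(z^2+\nu)^2\ge3(z^2+\nu)-\frac94$ bounds the eigenvalue below by $\sqrt3+3\nu-\frac{43}{12}$. Therefore

$$0.35<\nu_c<0.62 .$$

The limit (3) exists by subadditivity and does not depend on the boundary conditions. The functional is strongly convex in $\psi^2$, so $\Pi'$ exists and is 1-Lipschitz.

Dividing the Euler-Lagrange equation by $\psi$ and integrating gives $\Pi'(\nu)\ge\nu$.

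For an upper bound, the minimum equals $-\frac12\int\psi^4$, so $\Pi'^2\le2\Pi$. Let $y$ be the stationary solution of $y'=\dot B-2y$. From $\int(\psi'-y\psi)^2\ge0$ we get

$$2\Pi\le\mathbb E(\nu+y^2-2y)^2=\nu^2+\frac\nu2+\frac{19}{16}.$$

Hence $0.35<g_c<1.38$ and $1.3<C_*<3.9$.

In our normalization, the mean-field simulations of [6] place the threshold at $g\approx1.1\,(2\pi)^{-1/3}\approx0.6$. This corresponds to a prefactor near $2.6$, inside the interval above. The Theorem also shows that the fit $2.2\,U^{0.4}$ of [4] must cross over to the exponent $3/4$ at smaller $U$, as those authors expected.

## References

1. M. P. A. Fisher, P. B. Weichman, G. Grinstein and D. S. Fisher, Phys. Rev. B **40**, 546 (1989).
2. T. Giamarchi and H. J. Schulz, Phys. Rev. B **37**, 325 (1988).
3. N. V. Prokof'ev and B. V. Svistunov, Phys. Rev. Lett. **80**, 4355 (1998); S. Rapsch, U. Schollwöck and W. Zwerger, Europhys. Lett. **46**, 559 (1999).
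4. M. Gerster, M. Rizzi, F. Tschirsich, P. Silvi, R. Fazio and S. Montangero, arXiv:1510.01074.
5. G. M. Falco, T. Nattermann and V. L. Pokrovsky, Phys. Rev. B **80**, 104515 (2009); L. Pollet, C. R. Physique **14**, 712 (2013).
6. L. Fontanesi, M. Wouters and V. Savona, arXiv:0904.3643 and arXiv:0912.4257.
7. E. Altman, Y. Kafri, A. Polkovnikov and G. Refael, arXiv:0909.4096.
8. L. Pollet, N. V. Prokof'ev and B. V. Svistunov, Phys. Rev. B **89**, 054204 (2014); Z. Yao, L. Pollet, N. Prokof'ev and B. Svistunov, arXiv:1601.06185.
9. E. V. H. Doggen, G. Lemarié, S. Capponi and N. Laflorencie, arXiv:1704.02257.
10. R. Seiringer, J. Yngvason and V. A. Zagrebnov, arXiv:1207.7054; M. Könenberg, T. Moser, R. Seiringer and J. Yngvason, arXiv:1407.3568.
11. J. Fröhlich and T. Spencer, Commun. Math. Phys. **81**, 527 (1981).
12. P. Dario, D. van Engelenburg and C. Garban, arXiv:2604.24743.
13. T. Delmotte, Rev. Mat. Iberoam. **15**, 181 (1999).
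14. Y. V. Fyodorov, P. Le Doussal, A. Rosso and C. Texier, arXiv:1703.10066.
15. E. B. Davies and B. Simon, J. Funct. Anal. **59**, 335 (1984).
16. A. J. Leggett, Phys. Rev. Lett. **25**, 1543 (1970).
17. E. L. Pollock and D. M. Ceperley, Phys. Rev. B **36**, 8343 (1987).
18. C.-E. Pfister, Commun. Math. Phys. **79**, 181 (1981).
19. C. L. Kane and M. P. A. Fisher, Phys. Rev. Lett. **68**, 1220 (1992).
20. C. Hoffman, Commun. Math. Phys. **254**, 1 (2005).
21. M. Hoffmann-Ostenhof and T. Hoffmann-Ostenhof, Phys. Rev. A **16**, 1782 (1977).
22. J. Borcea and P. Brändén, Invent. Math. **177**, 541 (2009).
23. N. Dirr, P. W. Dondl, G. R. Grimmett, A. E. Holroyd and M. Scheutzow, Electron. Commun. Probab. **15**, 14 (2010).
24. S. G. Bobkov, A. Marsiglietti and J. Melbourne, arXiv:2007.11030; J. Jakimiuk, D. Murawski, P. Nayar and S. Słobodianiuk, arXiv:2205.04069; H. Aravinda, arXiv:2212.09115.
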